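\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[small]{caption}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\score}{\mathrm{sc}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Linear-time list recovery from errors, up to capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hemenway and Wootters proved that high-rate expander codes can be list recovered from erasures in linear time, and asked whether the same is possible for errors. We show that it is, using a randomized algorithm. The main tool is a version of the power method that runs in $O(n)$ time on expanders.

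We also construct explicit codes of any rate $R$, over constant-size alphabets, that can be encoded, and list recovered from a $1-R-\eps$ fraction of errors, in \emph{deterministic} linear time on a unit-cost RAM. For list decoding, the list size is $O(1/\eps)$. A variant has linear-size encoding circuits and a randomized linear-time decoder. The fastest previous decoders for capacity-achieving codes ran in near-linear time.
\end{abstract}

\section{Introduction}

Suppose that a codeword $c$ of a code $\cC\subset\Sigma^N$ is sent, and that the receiver learns only a set $S_i$ of at most $\ell$ candidates for each symbol $c_i$. Suppose also that a $\rho$ fraction of these sets miss the true symbol. \emph{List recovery} is the task of finding every codeword that could have been sent. The case $\ell=1$ is \emph{list decoding}. For a code of rate $R$ the answer can be short only when $\rho\le 1-R$, and codes that approach this limit are said to \emph{achieve capacity}. This paper shows that capacity can be achieved in time $O(N)$.

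\subsection{List recovery}

The first linear-time list recovery algorithms, due to Guruswami and Indyk~\cite{GI03}, were for codes of very small rate. Hemenway and Wootters~\cite{HW15} reached rate close to $1$, but only for \emph{erasures}, where the receiver is told which sets to ignore. They pointed out that handling errors would give linear-time list decoding up to capacity, and left this as their main open question.

Later work has come close to linear time (see Figure~\ref{fig:lit}). Tensor codes give almost-linear time~\cite{HRW17,KRRSS19,FRW26}. Folded Reed--Solomon and multiplicity codes, whose alphabets grow with $N$, can be decoded in time $\tilde O(N)=N\cdot\poly(\log N)$~\cite{GHKS24,GHKS25,AHS25}. The results closest to ours are those of Srivastava and Tulsiani~\cite{ST25} and Jeronimo and Singh~\cite{JS25}, who decode expander-based codes up to capacity in randomized time $\tilde O(N)$. Expander-based codes also match the best list sizes known for linear codes~\cite{JMST25,GGH26}. The recent survey of Kumar and Ron-Zewi~\cite[Section 8]{KR26} lists both linear-time decoding and linear-time encoding of capacity-achieving codes as open problems.

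\begin{figure}[t]
\centering\small
\begin{tabular}{|l|c|c|c|c|}
\hline
Source & Corruption at rate $R$ & Alphabet & Recovery time & Deterministic\\
\hline\hline
\cite{HW15} & $1-R-\eps$ erasures & $O(1)$ & $O(N)$ & yes\\
\cite{FRW26} & $1-R-\eps$ errors & $O(1)$ & $N^{1+\eps}$ & yes\\
\cite{GHKS24,GHKS25} & $1-R-\eps$ errors & $\poly(N)$ & $\tilde O(N)$ & no\\
\cite{AHS25} ($\ell=1$) & $1-R-\eps$ errors & $\poly(N)$ & $\tilde O(N)$ & yes\\
\cite{ST25,JS25} & $1-R-\eps$ errors & $O(1)$ & $\tilde O(N)$ & no\\
\hline\hline
Theorem~\ref{thm:cap}(a) & $1-R-\eps$ errors & $O(1)$ & $O(N)$ & yes\\
Theorem~\ref{thm:cap}(b) & $1-R-\eps$ errors & $O(1)$ & $O(N)$ & no\\
\hline
\end{tabular}
\caption{Fast list decoding and list recovery up to capacity, for constant $\ell$ and $\eps$. All list sizes are constant. Both of our constructions have linear-time encoders, and in (b) the encoder is a circuit of linear size.}
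\label{fig:lit}
\end{figure}

\subsection{Expander codes}

An expander code~\cite{T81,SS96} places symbols on the edges of an expander, and requires those around each vertex to form a word of a short inner code. It is easy to list recover at each vertex separately. The difficulty is to decide which of the local answers belong together.

For erasures, \cite{HW15} guesses the symbol on one edge and follows the consequences through the graph. A single error can derail this process. The algorithms of \cite{ST25,JS25} instead use a weak regularity decomposition~\cite{FK99}, which tolerates errors. Finding one amounts to finding approximate top eigenvectors of a sparse matrix, and the usual power method needs about $\log n$ passes over an $n$-vertex graph to do so. We show that on an expander all of these passes together can be simulated in time $O(n)$.

\subsection{Our contributions}

\begin{enumerate}
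\item \textbf{Linear-time list recovery of expander codes from errors} (Theorem~\ref{thm:main}). This extends the main theorem of \cite{HW15} from erasures to errors. At rate $1-\gamma$ it also raises the radius from $\Omega(\gamma^3)$ to $\Omega(\gamma^2)$, and removes one exponential from the list size. Unlike the algorithm of \cite{HW15}, ours is randomized. It fails with probability $\exp(-n^{\Omega(1)})$.
\item \textbf{Deterministic linear time at high rate} (Theorem~\ref{thm:det}). Using a different code, we remove the randomness and also encode in linear time.
\item \textbf{Linear-time encoding and list recovery up to capacity} (Theorem~\ref{thm:cap}). To our knowledge these are the first capacity-achieving codes with a linear-time decoder for errors, even for $\ell=1$ and even allowing randomness.
\end{enumerate}

\section{Definitions and Notation}\label{sec:defs}

Distances between words are relative. The rate of $\cC\subset\Sigma^N$ is $\log_{|\Sigma|}|\cC|/N$.

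\begin{definition}[List recoverability from errors]
A word $c$ is \emph{$\rho$-close} to sets $S_1,\dots,S_N\subset\Sigma$ if $c_i\notin S_i$ for at most $\rho N$ indices $i$. A code is \emph{$(\rho,\ell,L)$-list recoverable} if, whenever $|S_i|\le\ell$ for all $i$, at most $L$ codewords are $\rho$-close. A list recovery algorithm outputs exactly these codewords, together with their messages if an encoder has been specified.
\end{definition}

The agreement parameter $\alpha$ of \cite{HW15} corresponds to $1-\rho$.

We measure time on a unit-cost RAM with $O(\log N)$-bit words, as is customary for expander codes. The input is stored one symbol per word. A randomized algorithm may draw a uniform integer from a given range in one step. A code is \emph{explicit} if its description, including any graphs and tables, can be computed deterministically in time $\poly(N)$. This is done once and is not charged to the encoder or decoder. Constants in running times and failure probabilities may depend on every parameter except the length. \emph{With high probability} means with probability $1-\exp(-\Omega(N^{1/60}))$.

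For real functions on a finite set we write $\langle f,g\rangle=\EE_u f(u)g(u)$, $\|f\|^2=\langle f,f\rangle$ and $\|f\|_1=\EE_u|f(u)|$, where $u$ is uniform. For a matrix, $\|\cdot\|$ is the operator norm. A symmetric stochastic matrix $P$ is \emph{$\lambda$-expanding} if $\|Pf\|\le\lambda\|f\|$ whenever $\EE f=0$. A $d$-regular graph $H=(V,E)$ is a \emph{$\lambda$-expander} if its normalized adjacency matrix $A$ is $\lambda$-expanding. For every even $d$ and all large $n$ there are explicit $n$-vertex expanders with $\lambda\le3/\sqrt d$~\cite{Alon21}. For $B\subset V$, the fraction of neighbors of $v$ that lie in $B$ is $A1_B(v)$, and Chebyshev's inequality gives
\begin{equation}\label{eq:sample}
\#\bigl\{v:\ \bigl|A1_B(v)-|B|/n\bigr|\ge\eta\bigr\}\le(\lambda/\eta)^2|B|.
\end{equation}

\begin{definition}[Expander code~\cite{T81,SS96}]
Fix an order on the edges at each vertex of $H$. For $c\in\Sigma^E$, let $c|_v\in\Sigma^d$ list the symbols at $v$. For $\cC_0\subset\Sigma^d$, set $\cC(H,\cC_0)=\{c: c|_v\in\cC_0\text{ for all }v\}$.
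\end{definition}

If $\cC_0$ is linear of rate $R_0$, then counting constraints shows that this code has rate at least $2R_0-1$.

\begin{definition}[AEL code~\cite{AEL95}]
Let $\cC_0\subset\Sigma^d$, and let $\cC_1$ be a code with coordinates $V$ whose symbols are messages of $\cC_0$. Given a word of $\cC_1$, each vertex $u$ encodes its symbol with $\cC_0$ and sends one coordinate to each neighbor. The corresponding word of $\mathrm{AEL}(H,\cC_0,\cC_1)\subset(\Sigma^d)^V$ has at position $v$ the $d$ values that $v$ receives.
\end{definition}

The rate of an AEL code is the product of the two rates. We need two known facts about unique decoding, whose proofs are recalled in Appendix~\ref{app:unique}.

\begin{lemma}[\cite{SS96,Z01}]\label{lem:clean}
Let $\cC_0$ have distance $\delta_0$, let $H$ be an $n$-vertex $\lambda$-expander with $\lambda\le\delta_0/8$, and let $c\in\cC(H,\cC_0)$. Given words $x^v\in\cC_0$ with $x^v=c|_v$ for all but $\delta_0n/4$ vertices $v$, one can find $c$ deterministically in time $O(n)$.
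\end{lemma}

\begin{lemma}[\cite{Spi96,GI05}]\label{lem:spiel}
For every $\gamma>0$ there is a $\delta>0$ such that, for all large $k$, there is an explicit systematic binary linear code of dimension $k$ and length at most $(1+\gamma)k$ with the following properties. It is encodable in time $O(k)$, by a circuit of size $O(k)$, and it is deterministically decodable from $\delta k$ errors in time $O(k)$.
\end{lemma}

We always run these decoders with a clock, so that they halt in linear time on every input.

\section{Results and constructions}

We first state our two results on high-rate codes, and then use them to approach capacity.

\subsection{High-rate codes with linear-time recovery from errors}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ for which the following holds. Let $\cC_0\subset\Sigma^d$ have distance $\delta_0$ and be $(\rho_0,\ell,L)$-list recoverable. Let $0<\eps<\delta_0$, and let $H$ be a $d$-regular $\lambda$-expander on $n$ vertices with $\lambda\le(\eps/2L)^C$. Then $\cC(H,\cC_0)$ is $(\rho,\ell,L')$-list recoverable, where
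\[
\rho=\rho_0(\delta_0-\eps)\qquad\text{and}\qquad L'\le\exp\bigl((2L/\eps)^C\bigr).
\]
A randomized algorithm running in time $O(n)$ finds the list with high probability.
\end{theorem}

For $\ell=1$, this radius and a list size of this form were obtained in \cite{ST25}, in time $\tilde O(n)$ and with a smaller exponent than our $C$.

To instantiate the theorem, take a random linear inner code of rate $1-\gamma/2$ over a field of size $(2\ell)^{\Theta(1/\gamma)}$. For large $d$ it typically has distance $\Omega(\gamma)$ and is $(\gamma/4,\ell,(\ell/\gamma)^{O(\ell/\gamma)})$-list recoverable~\cite{LS25}. These parameters do not depend on $d$, so we may take $d$ large enough to meet the condition on $\lambda$. We obtain explicit linear expander codes of rate $1-\gamma$ that are list recoverable in linear time from an $\Omega(\gamma^2)$ fraction of errors, with list size $\exp((\ell/\gamma)^{O(\ell/\gamma)})$.

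The same method applies to AEL codes whose outer code is only uniquely decodable.

\begin{theorem}\label{thm:ael}
There is an absolute constant $C$ for which the following holds. Let $\cC_0$ be as in Theorem~\ref{thm:main}, and let $0<\eps<\min(\rho_0,\delta_0)$. Let $\cC_1$ be encodable, and decodable from a $\rho_1$ fraction of errors, in time $O(n)$. If $\lambda\le(\eps\rho_1/(L+\ell))^C$, then $\mathrm{AEL}(H,\cC_0,\cC_1)$ can be list recovered from lists of size $\ell$ and a $\min(\rho_0,\delta_0)-\eps$ fraction of errors in time $O(n)$, with high probability.
\end{theorem}

If we are free to design the code, then no randomness is needed.

\begin{theorem}\label{thm:det}
For every $\ell$ and $\gamma>0$ there are $\rho,\delta>0$ and integers $L,b$ such that the following holds for all large $k$. There is an explicit $\F_2$-linear code over $\F_2^b$ with $k$ message bits, rate at least $1-\gamma$ and distance at least $\delta$, which is $(\rho,\ell,L)$-list recoverable. Encoding and list recovery take deterministic time $O(k)$.
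\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:ael} are proved in Section~\ref{sec:main}. Theorem~\ref{thm:det} is proved, independently, in Section~\ref{sec:det}.

\subsection{Linear-time codes approaching capacity}

\begin{theorem}\label{thm:cap}
Fix $\ell\ge1$ and $R,\eps>0$ with $R+\eps<1$. For every large message length there is an explicit $\F_2$-linear code of rate at least $R$, over an alphabet of constant size, which is $(1-R-\eps,\ell,L)$-list recoverable with
\[
L\le\Bigl(\frac{\ell}{R+\eps}\Bigr)^{8(R+\eps)/\eps},\qquad\text{and with } L\le\lceil8/\eps\rceil\text{ if }\ell=1.
\]
Writing $N$ for its length, the code can be chosen to have either of these properties.
\begin{enumerate}
\item[(a)] Encoding and list recovery take deterministic time $O(N)$.
\item[(b)] Encoding takes time $O(N)$ and is done by a circuit of size $O(N)$. List recovery takes time $O(N)$ and succeeds with high probability.
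\end{enumerate}
\end{theorem}

For fixed $R$, the list size $O(1/\eps)$ is optimal up to a constant factor~\cite{ST20}. The bound for general $\ell$ matches the best one known for linear codes with any running time~\cite{BCDZ25a,GGH26}, up to a constant in the exponent. Both bounds come from known results on subspace designs, which we now state.

\begin{definition}
An $\F_2$-linear code $\cC\subset(\F_2^b)^N$ is an \emph{$(r,\kappa)$-design} if every subspace $U\subset\cC$ of dimension at most $r$ satisfies $\EE_{i}\dim U_i\le\kappa\dim U$, where $U_i=\{c\in U:c_i=0\}$.
\end{definition}

\begin{theorem}[{\cite{BCDZ25a,CZ25}, as stated in \cite[Section 2]{GGH26}}]\label{thm:design}
Let $\cC$ be an $(r,\kappa)$-design.
\begin{enumerate}
\item[(i)] If $\eta>0$, $r\ge\lceil\ell/\eta\rceil$ and $\rho<1-\kappa-\eta$, then $\cC$ is $\bigl(\rho,\ell,(\ell/(\kappa+\eta))^{(\kappa+\eta)/\eta}\bigr)$-list recoverable.
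\item[(ii)] If $\rho<\frac r{r+1}(1-\kappa)$, then $\cC$ is $(\rho,1,r)$-list recoverable.
\end{enumerate}
\end{theorem}

Appendix~\ref{app:design} proves the next two lemmas in the form that we use.

\begin{lemma}[cf.\ \cite{BCDZ25b}]\label{lem:short}
Let $R,\eta>0$ with $R+5\eta<1$. Put $r=\lceil\ell/\eta\rceil$ and $b=\lceil(r+2)/\eta\rceil$, and let $R_0\in[R+\eta,R+2\eta]$ be a multiple of $1/b$. For every $d$ one can find, in time $2^{O(d^2)}$, an $(r,R+3\eta)$-design of rate $R_0$ in $(\F_2^b)^d$. It has distance at least $1-R-3\eta$, and it is $(1-R-5\eta,\ell,L_0)$-list recoverable with $L_0$ independent of $d$.
\end{lemma}

\begin{lemma}[cf.\ \cite{GGH26}]\label{lem:lift}
Let $\cC_0$ be an $(r,\kappa)$-design with a linear encoder, and let $\cC_1$ be $\F_2$-linear with distance $\delta_1$. If $\lambda\le(\eta/r)(\delta_12^{-r^2})^{1/2}$, then $\mathrm{AEL}(H,\cC_0,\cC_1)$ is an $(r,\kappa+\eta)$-design.
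\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Let $\eta=\eps/8$, and take $r,b,R_0,L_0$ from Lemma~\ref{lem:short}. We choose three ingredients, in this order.
\begin{enumerate}
\item A code $\cC_1$ of rate at least $1-\eta/2$. For (a) it comes from Theorem~\ref{thm:det}, with input list size $L_0$. For (b) it comes from Lemma~\ref{lem:spiel}. Let $\rho_1>0$ be a constant such that $\cC_1$ has distance at least $2\rho_1$ and its decoder handles a $2\rho_1$ fraction of errors.
\item A large even constant $d$, divisible by the number of bits in a symbol of $\cC_1$, and the code $\cC_0$ of length $d$ from Lemma~\ref{lem:short}. Group the symbols of $\cC_1$ into $N$ blocks of $R_0bd$ bits, padding the last with zeros. For long messages, the grouped code has rate at least $1-\eta$ and distance at least $\rho_1$, and its decoder handles a $\rho_1$ fraction of bad blocks.
\item A $d$-regular expander $H$ on $N$ vertices with $\lambda\le3/\sqrt d$. Since $r$, $L_0$ and $\rho_1$ do not depend on $d$, we may assume that $\lambda$ is as small as we like in terms of them.
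\end{enumerate}
Let $\cC=\mathrm{AEL}(H,\cC_0,\cC_1)$. Its rate is at least $(R+\eta)(1-\eta)\ge R$. Its encoder adds $O(N)$ gates to that of $\cC_1$.

By Lemma~\ref{lem:lift}, $\cC$ is an $(r,\kappa)$-design for every $\kappa\ge R+4\eta$. Letting $\kappa$ increase to $R+7\eta$ in Theorem~\ref{thm:design}(i) gives the first bound on $L$. For $\ell=1$ we have $\frac r{r+1}(1-R-4\eta)\ge1-R-5\eta$, so part (ii) gives $L\le r=\lceil8/\eps\rceil$.

The decoder for (b) is given by Theorem~\ref{thm:ael}, with $\rho_0=1-R-5\eta$ and slack $3\eta$. For (a) we use the reduction that \cite{HW15} adapts from Meir. The input lists give a set of at most $\ell$ candidates for each value sent by a vertex $u$. We list recover $\cC_0$ from these sets, at radius $1-R-5\eta$, by brute force. Suppose that a codeword agrees with the input on an $R+8\eta$ fraction of positions. By \eqref{eq:sample}, its block at $u$ is among the at most $L_0$ results for all but $(\lambda/3\eta)^2N\le\rho_1N$ vertices $u$. So list recovering $\cC_1$ yields a constant number of messages, including the right one. We encode each of them and keep those that are close to the input.
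\end{proof}

\section{Recovery procedure and proofs of Theorems~\ref{thm:main} and~\ref{thm:ael}}\label{sec:main}

The decoder, Algorithm~\ref{alg:main}, has three steps. It computes a short list at every vertex (Section~\ref{ssec:local}). It then computes a constant number of tables, such that each nearby codeword is singled out in most local lists by one of them (Sections~\ref{ssec:power} and~\ref{ssec:net}). Finally it turns each table into a codeword (Section~\ref{ssec:finish}). This outline follows \cite{ST25,JS25}. The new part is the linear-time algorithm for the second step.

\subsection{Local lists and their scores}\label{ssec:local}

Given the sets $S_e$ for $e\in E$, let $\cL_v$ consist of the words of $\cC_0$ that are $\rho_0$-close to the sets at $v$. Then $|\cL_v|\le L$, and brute force finds all these lists in time $O(n)$.

It helps to forget the code for now. Suppose that each vertex has $p$ \emph{labels}, and that we are given a symmetric \emph{compatibility} relation between labels at adjacent vertices. A \emph{partial labeling} is a map $\pi:G\to[p]$ with $G\subset V$. The \emph{score} of label $i$ at $u$ is
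\[
\score_\pi(u,i)=\frac1d\,\#\{v\in G:\ uv\in E,\ (v,\pi(v))\text{ is compatible with }(u,i)\}.
\]
There are exponentially many partial labelings, but they have few essentially different score tables.

\begin{lemma}\label{lem:score}
There is an absolute constant $C_1$ for which the following holds. Let $\eta\le1/2$ and $\lambda\le(\eta/p)^{C_1}$. In time $O(n)$ one can compute $\exp(\poly(p/\eta))$ tables $T:V\times[p]\to\R$ that, with high probability, have this property: for every partial labeling $\pi$, some table satisfies $\max_i|T(u,i)-\score_\pi(u,i)|\le\eta$ for all but $\eta n$ vertices $u$.
\end{lemma}

We prove this in the next two subsections.

\subsection{The power method in linear time}\label{ssec:power}

Until the proof of Lemma~\ref{lem:score}, $X$ is an arbitrary set and $n=|X|$.

\begin{definition}[Walk matrix]
A symmetric matrix $M\in\R^{X\times X}$ is a \emph{$\lambda$-walk matrix} if it comes with a constant-time randomized \emph{step} of the following kind. On input $u$, the step returns $v\in X$ and $\sigma\in\{-1,0,1\}$ with $\EE[\sigma f(v)]=Mf(u)$ for all $f$, and the transition matrix $P$ of $u\mapsto v$ is $\lambda$-expanding.
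\end{definition}

We have $|M_{uv}|\le P_{uv}$. So $M$ does not increase $\|\cdot\|$ or the maximum norm, and
\begin{equation}\label{eq:l1}
\|Mf\|\le\bigl\|P|f|\bigr\|\le\|f\|_1+\lambda\|f\|.
\end{equation}
Let $\be_u=n1_{\{u\}}$, so that $\langle f,\be_u\rangle=f(u)$, $\|\be_u\|_1=1$ and $\|\be_u\|^2=n$. Then
\begin{equation}\label{eq:spread}
\|M^s\be_u\|^2\le\|P^s\be_u\|^2\le1+n\lambda^{2s}.
\end{equation}
An \emph{$s$-walk} from $u$ takes $s$ successive steps, and returns the endpoint $v$ and the product $\sigma$ of the signs. It satisfies $\EE[\sigma f(v)]=M^sf(u)$ and, by symmetry, $\EE[\sigma\be_v]=M^s\be_u$.

\begin{theorem}\label{thm:power}
Let $1/\tau\ge16$ be an integer, and let $M$ be a $\lambda$-walk matrix with $\lambda\le\tau^{405}$. There is an algorithm that always runs in time $O(n)$ and, if $\|M\|\ge\tau$, with high probability returns $z\ne0$ with $\|Mz\|\ge\frac14\tau^3\|z\|$.
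\end{theorem}

The idea is that a vector which is about to be multiplied by $M^{2s}$ need only be known on an $\exp(-\Theta(s))$ fraction of $X$. Indeed, by \eqref{eq:spread}, the multiplication damps the sampling noise much faster than it damps the signal. We therefore apply $M^{2s}$ for $s=s_0,s_0/2,\dots,1$, where $s_0=\Theta(\log n)$, using denser and denser samples. The costs form a convergent series. To get from one sample to the next we run walks from both ends and let them meet, a device familiar from sublinear algorithms~\cite{GR00,BL15}.

Assume that $n$ is large. Put $\theta=\tau^3\le2^{-12}$ and $K_s=\theta^{-9s}$. Let $s_0\ge2$ be the largest power of two with $K_{s_0}^{15}\le n$, and write $K_*=K_{s_0}$. Then
\begin{equation}\label{eq:params}
K_{2s}=K_s^2,\qquad\lambda^{2s}\le K_s^{-30},\qquad K_*^{15}\le n<K_*^{30},\qquad n\lambda^{2s_0}\le1.
\end{equation}

The input $z$ to a stage is of one of two types. Each type has a rule for drawing a pair $(u,x)$ with $|x|\le1$ and $\EE[x\be_u]=z$. We write $\nu=(\EE x^2)^{1/2}$.
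\begin{itemize}
\item A function $z:X\to[-1,1]$. Here $u$ is uniform and $x=z(u)$, so $\nu=\|z\|$.
\item When $s=s_0$, a \emph{seed} $z=\frac12\be_u$. Here $u$ is fixed and $x=\nu=\frac12$.
\end{itemize}
In both cases $\|M^sz\|^2\le2\nu^2$, and $M^{2s}z$ takes values in $[-1,1]$. For a seed, this follows from \eqref{eq:spread}, \eqref{eq:params} and $M^{2s}\be_u(v)=\langle M^s\be_u,M^s\be_v\rangle$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{$s\le s_0$ and $z$ as above. Let $K=K_s$ and $m=\lceil n/K^6\rceil$.}
\KwOut{Query access to a function $z':X\to[-1,1]$.}
\For{$a=1,\dots,m$ independently}{
Draw $(u,x)$. Run $K^5$ independent $s$-walks from $u$, and let $Y_a$ be the average of $x\sigma\be_v$ over them.\;
}
Store the sparse vector $w=\frac1m\sum_aY_a$.\;
When $z'(u)$ is first requested, run $K^2$ fresh $s$-walks from $u$ and average $\sigma w(v)$ over them. Clip the result to $[-1,1]$, round it to a multiple of $1/n$, and record it as $z'(u)$.\;
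\caption{One stage of the power method}\label{alg:stage}
\end{algorithm}

In the analysis we imagine that all values of $z'$ are drawn at once.

\begin{lemma}\label{lem:stage}
If $\nu\ge1/K_*$, then $\|z'-M^{2s}z\|\le\theta^{4s}\nu$, except with probability $2\exp(-K_*^3/32)$.
\end{lemma}

\begin{proof}
Let $y=M^{2s}z$ and $D=1+n\lambda^{2s}$. By \eqref{eq:params}, $D/m\le K^6/n+K^{-24}\le1/K$. The $Y_a$ are independent with mean $M^sz$. By \eqref{eq:spread}, we have $\|M^sY_a\|^2\le x^2D$ and $\EE\|Y_a\|^2\le\nu^2(D+n/K^5)$. Therefore
\[
\EE\|M^sw-y\|^2\le\frac{\nu^2D}m\le\frac{\nu^2}K,\qquad
\EE\|w\|^2\le\|M^sz\|^2+\frac{\nu^2(D+n/K^5)}m\le2K\nu^2.
\]
Given $w$, the average computed at $u$ in the last line has mean $M^sw(u)$ and variance at most $P^s(w^2)(u)/K^2$. The mean of this variance bound over $u$ is $\|w\|^2/K^2$. Let $\tilde z$ be the function after clipping and before rounding, and let $\Phi=\|\tilde z-y\|^2$. Clipping can only move a value closer to $y(u)\in[-1,1]$, so $\EE\Phi\le3\nu^2/K$.

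Next we show that $\Phi$ is concentrated. Since $\|Y_a\|_1\le1$, replacing one $Y_a$ changes $w$ by at most $2/m$ in $\|\cdot\|_1$. A walk from a uniform point ends at a uniform point. So if we keep the same walks in the last line, $\tilde z$ changes by at most $2/m$ in expected $\|\cdot\|_1$, and $\EE[\Phi\mid w]$ changes by at most $8/m$. Put $t=K_*^{-3}$. McDiarmid's inequality gives $\EE[\Phi\mid w]\le\EE\Phi+t$, except with probability $\exp(-mt^2/32)$. Given $w$, $\Phi$ is an average of $n$ independent variables in $[0,4]$. So Hoeffding's inequality gives $\Phi\le\EE[\Phi\mid w]+t$, except with probability $\exp(-nt^2/8)$. Note that $nt^2\ge mt^2\ge K_*^3$. Outside these two events,
\[
\|z'-y\|\le\sqrt{3\nu^2/K+2t}+\frac1n\le\frac{2\nu}{\sqrt K}+\frac2{K_*^{3/2}}\le\frac{4\nu}{\sqrt K}\le\theta^{4s}\nu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
\emph{Choosing a seed.} Let $s=s_0$ and $y_u=\frac12M^{2s}\be_u$. Let $\varphi$ be a unit eigenvector of $M$ whose eigenvalue has absolute value at least $\tau$. By \eqref{eq:l1}, $\|\varphi\|_1\ge\tau/2$. By Cauchy--Schwarz, at least a $\tau^2/16$ fraction of the points $u$ then have $|\varphi(u)|\ge\tau/4$. For these points,
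\[
\|y_u\|\ge|\langle y_u,\varphi\rangle|\ge\tau^{2s+1}/8\ge2\theta^s.
\]
Try $\lceil\sqrt{K_*}\rceil$ uniform seeds. Since $\sqrt{K_*}\ge n^{1/60}$, with high probability one of them is such a point. For each seed, run Algorithm~\ref{alg:stage} and estimate $\|z'\|^2$ from $K_*^7$ uniform queries. By Hoeffding's inequality, the estimate is within $K_*^{-3}$ except with probability $2\exp(-2K_*)$. Together with Lemma~\ref{lem:stage}, this determines each $\|y_u\|$ to within $\frac12\theta^{4s}+K_*^{-3/2}\le\theta^{4s}$. So with high probability the seed $u$ with the largest estimate has $\|y_u\|\ge\theta^s$.

\emph{The iteration.} Let $z_{s_0}$ be the output of a fresh run of Algorithm~\ref{alg:stage} on this seed. For $s=s_0/2,\dots,2,1$, let $z_s$ be its output on $s$ and $z_{2s}$. We return $z_1$. It suffices to show that, with high probability, every stage satisfies
\begin{equation}\label{eq:inv}
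\|M^sz_s\|\ge\tfrac14\theta^s\|z_s\|\qquad\text{and}\qquad\|z_s\|\ge\theta^{6s_0-3s}.
\end{equation}
The second bound exceeds $1/K_*$, so it lets us apply Lemma~\ref{lem:stage} at the next stage. We assume that none of these $O(\log\log n)$ applications fails.

Let $y$ be the vector that $z_s$ approximates. We first check that
\begin{equation}\label{eq:y}
\|M^sy\|\ge\tfrac12\theta^s\|y\|,\qquad\|z_s-y\|\le\tfrac18\theta^s\|y\|,\qquad\|y\|\ge2\theta^{6s_0-3s}.
\end{equation}
For $s=s_0$ we have $y=y_u$ and $\|y\|^2=\langle M^sy,\frac12M^s\be_u\rangle\le\|M^sy\|$. All three bounds now follow from $\|y\|\ge\theta^s$ and Lemma~\ref{lem:stage}. For $s<s_0$ we have $y=M^{2s}z_{2s}$, and \eqref{eq:inv} for $2s$ gives $\|y\|\ge\frac14\theta^{2s}\|z_{2s}\|\ge\frac14\theta^{6s_0-4s}$. This gives the third bound and, with Lemma~\ref{lem:stage}, the second. Since $M$ is symmetric, $j\mapsto\|M^jz_{2s}\|$ is log-convex. Hence $\|M^sy\|/\|y\|\ge(\|y\|/\|z_{2s}\|)^{1/2}\ge\frac12\theta^s$, which is the first bound.

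By \eqref{eq:y}, $\|M^sz_s\|\ge\frac38\theta^s\|y\|$ and $\frac78\|y\|\le\|z_s\|\le\frac98\|y\|$. This proves \eqref{eq:inv}.

\emph{Running time.} Stage $s$ runs $mK_s^5=O(n/K_s)$ walks of length $s$ to build $w$. It also makes $m$ queries to $z_{2s}$, each of which runs $K_{2s}^2=K_s^4$ walks of length $2s$. So it costs $O(ns/K_s)$, and these costs sum to $O(n)$. Each trial seed costs $O(ns_0/K_*+K_*^9s_0)$, so all the trials cost $O(ns_0/\sqrt{K_*})=O(n)$. Writing down $z_1$ costs $O(nK_1^2)=O(n)$. The vectors are held in a constant number of arrays of length $n$. These are initialized once, and afterwards cleared by revisiting only the entries that were used. All numbers are rationals with $O(\log n)$ bits.
\end{proof}

\subsection{From eigenvectors to score tables}\label{ssec:net}

We will apply Theorem~\ref{thm:power} repeatedly. The next lemma bounds the number of repetitions. Its proof is the local-to-global argument of Barak, Raghavendra and Steurer~\cite{BRS11}.

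\begin{lemma}\label{lem:rank}
Let $M$ be a $\lambda$-walk matrix, and let $h_1,\dots,h_k$ be orthonormal with $\|Mh_i\|\ge\zeta$. If $\lambda\le\zeta^2/2$, then $k\le2\zeta^{-8}$.
\end{lemma}

\begin{proof}
Let $x_u=(h_1(u),\dots,h_k(u))$ and $y_u=x_u\otimes x_u/|x_u|$, where $|\cdot|$ is Euclidean length and $y_u=0$ if $x_u=0$. Then $\EE|y_u|^2=\EE|x_u|^2=k$. For independent uniform $u,v$, orthonormality gives $\EE(x_u\cdot x_v)^2=k$. Hence $|\EE y_u|^2=\EE\,y_u\cdot y_v\le\EE|x_u\cdot x_v|\le\sqrt k$.

Now let $u$ be uniform and let $v$ be two steps of $P$ from $u$. Then $k\zeta^2\le\sum_i\langle h_i,M^2h_i\rangle\le\EE|x_u\cdot x_v|$. By Cauchy--Schwarz and expansion,
\[
k^2\zeta^4\le\EE\bigl[|x_u||x_v|\bigr]\cdot\EE[y_u\cdot y_v]\le k\bigl(\sqrt k+\lambda^2k\bigr).
\]
Thus $k^{-1/2}\ge\frac34\zeta^4$.
\end{proof}

The following is a weak regularity lemma. We prove it by refining a partition, in the manner of \cite{FK99}.

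\begin{lemma}\label{lem:net}
There is an absolute constant $C_2$ for which the following holds. Let $\gamma\le1/2$ and $\lambda\le\gamma^{C_2}$. Let $M$ be a $\lambda$-walk matrix, also given explicitly, with $O(1)$ nonzero entries per row, each a rational with $O(1)$ bits. In time $O(n)$ one can compute $\exp(\poly(1/\gamma))$ functions $g$ such that, with high probability, every $f:X\to[0,1]$ has $\|Mf-g\|\le\gamma$ for some $g$.
\end{lemma}

\begin{proof}
Let $\tau=1/\lceil32/\gamma^2\rceil$ and $\zeta=\tau^3/4$, and choose $C_2$ so that $\lambda\le\tau^{405}$. We maintain a partition of $X$, initially with one part. Let $\Pi$ be the operator that averages over the parts. Our first goal is
\begin{equation}\label{eq:regular}
\|M(I-\Pi)\|\le\gamma/4.
\end{equation}
For bounded $n$ the partition into singletons will do, so let $n$ be large.

The matrix $M'=\frac12M(I-\Pi)M$ is a $\lambda$-walk matrix. Its step consists of two steps of $M$, between which, with probability $1/2$, we negate the sign and move to a uniform point of the current part. The transition matrix is $\frac12P(I+\Pi)P$, which is $\lambda$-expanding. In each round we run Theorem~\ref{thm:power} on $M'$, and test in time $O(n)$ whether $z\ne0$ and $\|M'z\|\ge\zeta\|z\|$. If the test fails we stop. Unless Theorem~\ref{thm:power} has erred, we then have $\frac12\|M(I-\Pi)\|^2=\|M'\|<\tau$, which gives \eqref{eq:regular}.

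If the test passes, scale $z$ by a power of two so that $\frac12<\|z\|\le1$, and let $y=Mz$. Then $\|y\|\le1$ and $\|M(I-\Pi)y\|\ge\zeta$. Write $y=y'+y''$, where $y'$ consists of the entries of absolute value more than $16/\zeta$. Both $y'$ and $\Pi y'$ have norm at most $1$ and $\|\cdot\|_1$-norm at most $\zeta/16$. So \eqref{eq:l1} gives $\|M(I-\Pi)y'\|\le\zeta/8+2\lambda\le\zeta/4$. Let $h$ be $y''$ rounded toward zero to multiples of $\zeta/4$. Then $h$ takes $O(\zeta^{-2})$ values, and
\[
\|(I-\Pi)h\|\le1,\qquad\|M(I-\Pi)h\|\ge\zeta/2.
\]
Refine the partition by the level sets of $h$. The function $(I-\Pi)h$ is constant on the new parts, and is orthogonal to every function that is constant on the old parts. So these functions, taken over all rounds, are orthogonal. By Lemma~\ref{lem:rank} there are at most $2(2/\zeta)^8$ refinements, and the final partition has $O(1)$ parts.

Now compute $Mf'$ for each of the $O(1)$ functions $f':X\to\{0,\tau,2\tau,\dots,1\}$ that are constant on the parts. Given $f$, we may round $\Pi f$ to such an $f'$, and \eqref{eq:regular} gives $\|Mf-Mf'\|\le\gamma/4+\tau\le\gamma/2$. We output a maximal subfamily of the $Mf'$ with pairwise distances more than $\gamma/2$. Every $Mf$ is within $\gamma$ of an output.

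To count the outputs, let $W$ be the span of the eigenvectors of $M$ whose eigenvalues have absolute value at least $\gamma/8$. By Lemma~\ref{lem:rank}, $\dim W\le2(8/\gamma)^8$. Each output is within $\gamma/8$ of its projection to $W$. So the projections are $\gamma/4$-separated points of the unit ball of $W$, and there are at most $(1+8/\gamma)^{\dim W}$ of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:score}]
Let $X=V\times[p]$, and again write $n=|V|$. From $(u,i)$, step to a uniform label $j$ at a uniform neighbor $v$. Let $\sigma=1$ if the two labels are compatible, and $\sigma=0$ otherwise. The transition matrix is the tensor product of $A$ with the averaging operator on $[p]$, so this defines a $\lambda$-walk matrix $M$. If $f$ is the indicator of $\{(v,\pi(v)):v\in G\}$, then $\score_\pi=pMf$.

Apply Lemma~\ref{lem:net} with $\gamma=(\eta/p)^2$, and output the tables $T=pg$. Suppose $\|Mf-g\|\le\gamma$. A vertex at which $T$ errs by more than $\eta$ contributes at least $\eta^2/(p^3n)$ to $\|Mf-g\|^2$. So there are at most $\gamma^2p^3n/\eta^2\le\eta n$ such vertices.
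\end{proof}

\subsection{Turning score tables into codewords}\label{ssec:finish}

We return to the expander code. The labels at $v$ are the words of $\cL_v$, padded to $L$ labels by dummies that are compatible with nothing. Words at adjacent vertices are compatible if they agree on the shared edge.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{Sets $S_e\subset\Sigma$ of size at most $\ell$, for $e\in E$.}
Compute the lists $\cL_v$, and the tables of Lemma~\ref{lem:score} with $p=L$ and $\eta=\eps/16$.\;
\For{each table $T$}{
Each vertex $u$ \emph{announces} a word $x\in\cL_u$ with $T(u,x)>1-\delta_0+\eps/4$, if there is one.\;
Each vertex $v$ chooses a word $x^v\in\cC_0$ that agrees, on the shared edge, with as many of its neighbors' announcements as possible.\;
Run Lemma~\ref{lem:clean} on the words $x^v$. Output the result if it is a codeword that is $\rho$-close to the input.\;
}
\caption{List recovery of expander codes from errors}\label{alg:main}
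\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Algorithm~\ref{alg:main} spends time $O(n)$ on each table and outputs at most one word for it. So it is enough to show that every $\rho$-close codeword $c$ is output whenever the conclusion of Lemma~\ref{lem:score} holds.

Let $G=\{v:c|_v\in\cL_v\}$. A vertex outside $G$ has errors on more than a $\rho_0$ fraction of its edges. By Markov's inequality, $|G|\ge(1-\delta_0+\eps)n$. Let $\pi$ give each $v\in G$ the label $c|_v$, and let $T$ be a table that approximates $\score_\pi$.

At a vertex $u\in G$, the label $c|_u$ has score $A1_G(u)$. By \eqref{eq:sample}, this is at least $1-\delta_0+\eps/2$ for all but $(2\lambda/\eps)^2n\le\eta n$ vertices. At any vertex $u$, a word $x\ne c|_u$ of $\cC_0$ disagrees with $c$ on at least $\delta_0d$ edges, so its score is at most $1-\delta_0$. Hence there is a set $B$ with $|B|\le2\eta n=\eps n/8$ such that every $u\in G\setminus B$ announces $c|_u$, and no vertex outside $B$ makes a false announcement.

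Apply \eqref{eq:sample} to $G\setminus B$ and to $B$, with deviation $\eps/4$. All but $2(4\lambda/\eps)^2n\le\delta_0n/4$ vertices $v$ have more than a $1-\delta_0+\eps/2$ fraction of their neighbors in $G\setminus B$, and less than an $\eps/2$ fraction in $B$. At such a vertex, $c|_v$ agrees with more than $(1-\delta_0+\eps/2)d$ announcements, and every other word of $\cC_0$ agrees with fewer than this. So $x^v=c|_v$, and Lemma~\ref{lem:clean} returns $c$.
\end{proof}

\begin{remark}
If $\cC_0$ is list recoverable only from a $\rho_0$ fraction of erasures, as in \cite{HW15}, the same proof gives recovery from a $\rho_0(\delta_0-\eps)$ fraction of erasures. Take $\cL_v=\emptyset$ at vertices with too many erased edges, and let $\cL_v$ be the set of consistent words at the others.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:ael}]
The input lists $S_v$ give at most $\ell$ candidates for each value sent by $u$. Let $\cL_u$ consist of the words of $\cC_0$ that are $\rho_0$-close to these candidates. The labels at $u$ are the disjoint union of $\cL_u$ and $S_u$, padded to $p=L+\ell$. For adjacent $u,v$, declare $x\in\cL_u$ and $y\in S_v$ compatible if they agree on the value that $u$ sends to $v$. No other pairs are compatible. Apply Lemma~\ref{lem:score} with $\eta=\min(\eps/8,\rho_1/2)$. For each table, choose at each $u$ the word of $\cL_u$ with the largest entry (any word of $\cC_0$ if $\cL_u=\emptyset$). Then decode $\cC_1$, re-encode, and keep the result if it is close to the input.

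Let $c$ be a close codeword, let $G=\{v:c_v\in S_v\}$, and let $\pi(v)=c_v$. By \eqref{eq:sample}, all but $\eta n$ vertices $u$ have $A1_G(u)\ge1-\min(\rho_0,\delta_0)+\eps/2$. At these vertices the true inner word lies in $\cL_u$ and has score at least $1-\delta_0+\eps/2$. Every other word of $\cL_u$ has score at most $1-\delta_0$. So the table that approximates $\score_\pi$ makes the right choice at all but $2\eta n\le\rho_1n$ vertices, and $c$ is found.
\end{proof}

\section{Deterministic recovery and proof of Theorem~\ref{thm:det}}\label{sec:det}

The early stages of the algorithm above read only a small part of the input. An adversary who knew the coins could corrupt all of that part. To avoid randomness we therefore change the code.

We interleave many copies of a code that has a near-linear time decoder. A linear combination of the copies is again a codeword. We will see that a constant number of combinations, chosen after reading the input, suffice to tell the candidates apart at most positions. So the slow decoder is run only a constant number of times, on inputs much shorter than the whole word. Decoding a few rows and using them to choose among candidates is an idea from work on tensor and interleaved codes~\cite{GGR11,HRW17,KRRSS19}. Concatenating down to blocks that fit in a table is also a standard device.

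\subsection{A near-linear time base code}

Let $Q=2^w$, let $\omega$ generate $\F_Q^*$, and for a constant $b$ let $n=\lfloor(Q-1)/b\rfloor$. The \emph{folded Reed--Solomon} encoding~\cite{GR08} of $f\in\F_Q[X]$ has the symbols
\[
\bigl(f(\omega^{jb}),f(\omega^{jb+1}),\dots,f(\omega^{jb+b-1})\bigr),\qquad0\le j<n.
\]
With tables of powers and logarithms, which have $O(Q)$ entries, a field operation takes constant time.

\begin{lemma}\label{lem:frs}
For every $\ell$ and $\gamma\in(0,1/2)$ there are constants $b$, $L_F$, $\rho_F>0$ and $a\ge2$ such that the following holds for large $Q$, with $D=\lfloor(1-\gamma)bn\rfloor$. Given $n$ lists of size at most $\ell$, a deterministic algorithm running in time $O(Q\log^aQ)$ outputs the value tables of at most $L_F$ polynomials of degree less than $D$. These include every such polynomial whose encoding is $\rho_F$-close to the lists.
\end{lemma}

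This is close to known results, but the algorithm of \cite{GHKS25} is randomized, and the result of \cite{AHS25} quoted above is for list decoding. We give a proof in Appendix~\ref{app:frs}.

We also use the fast transform of Lin, Chung and Han~\cite{LCH14}. They give polynomials $X_0,\dots,X_{Q-1}$ over $\F_Q$, with $\deg X_i=i$, such that one can convert between coefficients in this basis and values on $\F_Q$, in either direction, with $O(Q\log Q)$ field operations and precomputed constants. This is $O(1)$ operations per bit of data.

\subsection{Interleaving}

\begin{lemma}\label{lem:inter}
Theorem~\ref{thm:det} holds if, instead of $b$ bits, the symbols have $\Theta(\log^ak)$ bits for a constant $a\ge2$.
\end{lemma}

\begin{proof}
\emph{The code.} Take the constants of Lemma~\ref{lem:frs}, and let $Q=2^w$ be the largest power of two below $k/\log^ak$. We first define a code $\cB$ with $Dw$ message bits. Read the message as the coefficients of a polynomial $f$ in the basis $X_0,\dots,X_{D-1}$. Write down its $n$ folded symbols. Add one more symbol, padded with zeros, holding the at most $b$ remaining values of $f$ on $\F_Q$. View the result as $bw$ binary words of length $n+1$, and encode each with the systematic code $\cU$ of Lemma~\ref{lem:spiel}. This gives an $\F_2$-linear code $\cB\subset(\F_2^{bw})^{n'}$ with $n'\le(1+\gamma)(n+1)$, which is encodable in time $O(Qw)$.

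Our code pads its message, splits it into $m=\lceil k/(Dw)\rceil=\Theta(\log^{a-1}k)$ pieces, and encodes each piece with $\cB$. Its $j$th symbol is the $bw\times m$ binary matrix $c_j$ whose columns are the $j$th symbols of these $m$ words. Encoding takes time $O(mQw)=O(k)$, and a symbol has $bwm=\Theta(\log^ak)$ bits. Since $m\to\infty$, the rate is $1-O(\gamma)$, which suffices after rescaling $\gamma$. Each matrix entry, read across all positions, is a word of $\cU$, so the distance is at least that of $\cU$. By linearity,
\begin{equation}\label{eq:hash}
(c_jh)_{j}\in\cB\qquad\text{for every codeword $c$ and every }h\in\F_2^m.
\end{equation}
Choose a constant $\rho>0$ such that $\rho n'\le\rho_Fn$ and $\cU$ corrects $2\rho n'$ errors.

\emph{Separating the candidates.} Let $S_j$ be the input lists. For each $j$ and each pair of distinct matrices $Y,Y'\in S_j$, take a nonzero row of $Y-Y'$. This gives a multiset of at most $\ell^2n'$ nonzero vectors in $\F_2^m$. We can find, in time $O(n'm)$, a vector $h$ that has inner product $1$ with at least half of them. To do so, fix the coordinates of $h$ in order, choosing the $i$th to satisfy at least half of the vectors whose last nonzero coordinate is $i$. Discard the satisfied vectors and repeat. After $p=\lceil\log_2(\ell^2/\rho)\rceil$ rounds we have vectors $h^1,\dots,h^p$, and at most $\rho n'$ rows are left. So $Y\mapsto(Yh^1,\dots,Yh^p)$ is injective on all but $\rho n'$ of the lists.

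\emph{Decoding.} For each $i\le p$, apply Lemma~\ref{lem:frs} to the lists $\{Yh^i:Y\in S_j\}$ at the first $n$ positions, and extend the results to words of $\cB$. This takes time $O(Q\log^aQ)=O(k)$. Then do the following for each of the at most $L_F^p$ ways to pick one result $y^i$ for every $i$.
\begin{enumerate}
\item At each position $j$, select a matrix $Y\in S_j$ with $Yh^i=y^i_j$ for all $i$. Select the zero matrix if there is none.
\item Decode each of the $bwm$ resulting binary words using $\cU$.
\item Invert the $m$ transforms to read off a message. Re-encode it, and output it if the codeword is $\rho$-close to the input.
\end{enumerate}
Each step takes time $O(k)$.

Let $c$ be $\rho$-close. By \eqref{eq:hash} and Lemma~\ref{lem:frs}, one of the choices has $y^i=(c_jh^i)_j$ for all $i$. For this choice, step 1 selects $c_j$ whenever $c_j\in S_j$ and the map above is injective on $S_j$. So it errs at no more than $2\rho n'$ positions, and step 2 recovers $c$.
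\end{proof}

\subsection{Reducing the alphabet}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Suppose that each symbol of a $(\rho',\ell',L)$-list recoverable code is encoded with a $(\rho'',\ell,\ell')$-list recoverable code. The concatenation is $(\rho'\rho'',\ell,L)$-list recoverable, because a close codeword has more than a $\rho''$ fraction of errors in at most a $\rho'$ fraction of the blocks. To find the list, we recover every block, then recover the outer code, and discard the results that are not close. Rates multiply, and so do lower bounds on distance.

We concatenate three $\F_2$-linear codes, each of rate at least $1-\gamma/3$. The outer code comes from Lemma~\ref{lem:inter}. It has $k$ message bits and symbols of $k_1=(\log k)^{\Theta(1)}$ bits. The middle code also comes from Lemma~\ref{lem:inter}. It has $k_1$ message bits and symbols of $k_2=(\log\log k)^{\Theta(1)}$ bits. The inner code comes from Lemma~\ref{lem:short}. It encodes $k_2$ bits, padded by $O(1)$ zeros, over an alphabet of constant size. We fix the constants from the inside out, so that the input list size of each code is the output list size of the one inside it.

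The inner code can be found in time $2^{O(k_2^2)}=k^{o(1)}$. Its encoder and its list recovery algorithm have only $2^{O(k_2)}=k^{o(1)}$ possible inputs, so we tabulate both, and one lookup costs $O(k_2)$. At each of the three levels, then, the time spent on a block is linear in its length. The total time is $O(k)$.
\end{proof}

\section{Conclusion and open questions}

High-rate expander codes can be list recovered from errors in linear time, and capacity can be achieved with deterministic linear-time encoding and decoding. Three questions remain.

First, we do not know how to derandomize Theorems~\ref{thm:main} and~\ref{thm:ael}. Doing so would give a single code with both linear-size encoding circuits and a deterministic linear-time decoder. Second, our decoders use unit-cost operations on $O(\log N)$-bit words. Can list decoding up to capacity be done by Boolean circuits of linear size? Third, our constants are very large, and we have not tried to reduce them. A decoder running in time $\poly(1/\eps)\cdot N$ would seem to need new ideas.

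\appendix

\section{Linear-time unique decoding from errors}\label{app:unique}

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
We work in synchronous rounds. In a round, each vertex collects the values that its neighbors assign to the shared edges, and adopts the nearest word of $\cC_0$, breaking ties in a fixed way. Let $B_t$ be the set of wrong vertices after $t$ rounds. A vertex of $B_{t+1}$ has at least a $\delta_0/2$ fraction of its neighbors in $B_t$. If $|B_t|\le\delta_0n/4$, then \eqref{eq:sample} gives $|B_{t+1}|\le(4\lambda/\delta_0)^2|B_t|\le|B_t|/4$. After the first round, a vertex needs updating only if one of its neighbors has just changed. The vertices that change in round $t$ lie in $B_{t-1}\cup B_t$. So the total work is $O(n+\sum_t|B_t|)=O(n)$.
\end{proof}

The proof also works if each vertex has its own inner code of distance $\delta_0$.

\begin{proof}[Proof of Lemma~\ref{lem:spiel}]
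Spielman~\cite{Spi96} gives explicit binary linear codes of some constant rate that have linear-size encoders and decode a constant fraction of errors in linear time. By padding, they exist for all message lengths.

To raise the rate, fix a small $\gamma'>0$. By the Gilbert--Varshamov bound, for all large $d$ there is a binary linear code $\cC_0$ of length $d$, rate at least $1-\gamma'$ and distance $\delta_0=\delta_0(\gamma')>0$. Write the message, padded with fewer than $d$ zeros, on the edges of a $d$-regular expander with $\lambda\le\delta_0/8$. Compute the syndrome of each vertex with respect to $\cC_0$, and append the Spielman encoding of all these syndromes to the message. This adds $O(\gamma'k)$ bits.

If $\delta$ is small enough, the decoder first recovers the syndromes. It then knows a coset of $\cC_0$ at each vertex. The nearest word of that coset is correct at all but $2\delta k$ vertices, and Lemma~\ref{lem:clean}, applied to the cosets, recovers the message.
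\end{proof}

\section{Subspace designs}\label{app:design}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
Let $k=R_0bd$ and $\kappa=R+3\eta\ge R_0+(r+2)/b$. Choose uniform linear maps $G_1,\dots,G_d:\F_2^k\to\F_2^b$. For $1\le j\le r$, there are at most $2^{kj+j^2d}$ ways to choose a $j$-dimensional space $U\subset\F_2^k$ and subspaces $W_1,\dots,W_d\subset U$. If $\sum_i\dim W_i>\kappa jd$, then the probability that every $G_i$ vanishes on $W_i$ is at most $2^{-b\kappa jd}\le2^{-kj-(r+2)jd}$. The total probability is at most $\sum_j2^{-2jd}<1$. So exhaustive search finds maps for which none of these events occurs. The case $j=1$ shows that $(G_1,\dots,G_d)$ is injective and that its image has distance at least $1-\kappa$. List recoverability follows from Theorem~\ref{thm:design}(i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Let $U$ be a subspace of the AEL code with $1\le\dim U\le r$. We induct on $\dim U$. Let $U^u$ consist of the words of $U$ whose $\cC_1$-symbol at $u$ is zero. Then $U^u\ne U$ for at least $\delta_1n$ vertices $u$. Since $U$ has at most $2^{r^2}$ subspaces, there is a $W\ne U$ such that $T=\{u:U^u=W\}$ has density at least $\delta_12^{-r^2}$.

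Let $g(v)=\dim U_v-\dim W_v\in[0,r]$. This is the dimension of the image of $U_v$ in $U/W$. For $u\in T$, taking the inner word at $u$ embeds $U/W$ in $\cC_0$. For each neighbor $v$ of $u$, the image of $U_v$ vanishes on the coordinate sent to $v$. Since $\cC_0$ is a design, $Ag(u)\le\kappa\dim(U/W)$. As $\|Ag-\EE g\|\le\lambda r$, we get
\[
\EE g\le\kappa\dim(U/W)+\lambda r\sqrt{n/|T|}\le(\kappa+\eta)\dim(U/W).
\]
Adding the inductive bound $\EE_v\dim W_v\le(\kappa+\eta)\dim W$ completes the proof.
\end{proof}

\section{Deterministic list recovery of folded Reed--Solomon codes}\label{app:frs}

We prove Lemma~\ref{lem:frs}. The first two steps are the decoder of Guruswami and Wang~\cite{GW13}, sped up by divide and conquer as in \cite{BL94,GHKS24}. The third is a deterministic form of the pruning of \cite{KRSW18}, in the spirit of \cite{AHS25}. It is simple here because $\rho_F$ may be tiny. We use the fact that multiplication and multipoint evaluation of polynomials take a near-linear number of field operations, deterministically~\cite{GG13}. Set
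\[
t=\lceil4\ell/\gamma\rceil,\qquad b=\lceil4t/\gamma\rceil,\qquad\rho_F=\gamma/2^{t+2},\qquad L_F=2\ell^{2^t}.
\]

\paragraph{Step 1: interpolation.}
We find polynomials $A_0,\dots,A_{t-1}$, not all zero and of degree at most $\gamma bn/4$, such that
\[
\sum_{i<t}A_i(\omega^{jb+h})\,y_{h+i}=0\qquad\text{for all $j$, all $(y_0,\dots,y_{b-1})\in S_j$, and all $0\le h\le b-t$.}
\]
These are at most $\ell bn$ conditions, each of the form $A(x)\cdot\xi=0$ with $x\in\F_Q$ and $\xi\in\F_Q^t$.

We maintain a nonsingular $t\times t$ polynomial matrix $B$ whose rows satisfy the conditions seen so far, together with upper bounds $e_i$ on the degrees of the rows. Initially $B=I$ and $e=0$. To add a condition $(x,\xi)$, compute $q=B(x)\xi$. If $q\ne0$, choose an index $p$ with $q_p\ne0$ and $e_p$ as small as possible. Subtract $q_i/q_p$ times row $p$ from each other row $i$. Then multiply row $p$ by $X-x$ and increase $e_p$ by one. This preserves the invariants. At the end $\sum_ie_i\le\ell bn$, so some row has degree at most $\ell bn/t\le\gamma bn/4$.

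Each update multiplies $B$ on the left by a matrix of degree at most one, which depends only on $x$, $q$ and $e$. We can therefore compute the product of the updates recursively. First compute the product $B_1$ for the first half of the conditions. Replace each remaining condition $(x,\xi)$ by $(x,B_1(x)\xi)$, using multipoint evaluation. Compute the product $B_2$ for these, starting from the updated $e$, and return $B_2B_1$. This takes time $\tilde O(Q)$.

Suppose that $\deg f<D$ and that the encoding of $f$ is $\rho_F$-close. Then
\[
F(X)=\sum_{i<t}A_i(X)f(\omega^iX)
\]
has degree less than $(1-3\gamma/4)bn$. It has at least $(1-\gamma/4)n(b-t+1)\ge(1-\gamma/2)bn$ roots. So $F=0$.

\paragraph{Step 2: a small subspace.}
After dividing the $A_i$ by a common power of $X$, we may assume that $\beta(Y)=\sum_iA_i(0)Y^i$ is nonzero. The coefficient of $X^j$ in $F$ is $\beta(\omega^j)f_j$ plus a linear combination of $f_0,\dots,f_{j-1}$. The set $Z=\{j<D:\beta(\omega^j)=0\}$ has size $r<t$. Let $U$ be the space of $f$ of degree less than $D$ for which this coefficient vanishes for all $j<D$ outside $Z$. Then $U$ contains all the close polynomials. Its elements are determined by the free coefficients $(f_j)_{j\in Z}$, so $\dim U=r$.

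Each vector of a basis of $U$ is found by forward substitution. To solve an interval of indices, we solve its first half, add the contribution of that half to the equations of the second half using $t$ polynomial multiplications, and then solve the second half. This takes time $\tilde O(Q)$. In the same time we evaluate the basis on $\F_Q$.

\paragraph{Step 3: pruning.}
The \emph{kernel} of a set of positions is the space of $f\in U$ whose encoding vanishes there. For $i=0,\dots,r$ we construct $m_i=\lfloor\gamma n/2^{i+1}\rfloor$ disjoint sets of positions, each of size at most $2^i$ and with a kernel of dimension at most $r-i$. For $i=0$ we take empty sets.

To pass from $i<r$ to $i+1$, set aside the sets whose kernels already have dimension less than $r-i$. Scan the others, keeping a stack of sets that all have the same kernel. If the stack is nonempty and the next set has a different kernel, pop one set and merge the two. Otherwise push the next set. Two different kernels of dimension $r-i$ meet in a space of smaller dimension, so the merged sets are as required.

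The sets left on the stack share a nonzero kernel. Fix $f\ne0$ in it. Since $\deg f<D$, the encoding of $f$ is nonzero at $\gamma n$ or more positions. At most $2^im_i\le\gamma n/2$ positions are in use, so at least $m_i$ of these positions are free. Add a different one to each set on the stack, which shrinks its kernel. We now have at least $m_i/2$ suitable sets, and we keep $m_{i+1}$ of them. The whole construction takes $O(n)$ field operations.

We end with $m=m_r$ disjoint sets, each of size at most $2^t$, such that an element of $U$ is determined by its symbols on any one of them. For large $n$ we have $m\ge2\rho_Fn$. For each set, try all of the at most $\ell^{2^t}$ choices of symbols from the lists. When a choice comes from an element of $U$, record the $r$ coordinates of that element. A $\rho_F$-close polynomial has no errors on at least $m/2$ of the sets, so it is recorded at least $m/2$ times. Sort the records, and output the elements that occur this often. There are at most $2\ell^{2^t}=L_F$ of them. \qed

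\end{document}
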